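\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[british]{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\IE}{{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{{\mathrm e}}
\newcommand{\ud}{{\mathrm d}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\ind}[1]{{\mathbf 1}\{#1\}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}

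\title{Coexisting phases in a one-dimensional exclusion process with positive jump rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a continuous-time exclusion process on a strip $\Z\times\{1,\ldots,N\}$ which has several stationary states at the same density. Particles jump to the adjacent columns at constant rates, and change lane at rates determined by their own column and its two neighbours. All these rates are strictly positive, translation invariant, and symmetric under reflection of the lanes. Nevertheless, at every density in $[\eps,1-\eps]$ there are two extremal translation-invariant stationary measures, with the particles keeping to opposite sides of the strip, and there is a stationary measure that breaks translation invariance. Thus the analogue of the positive rates conjecture for systems with one conservation law is false. The proof uses the particle current as the clock of a self-simulating automaton, and shows that the strongly correlated faults caused by density fluctuations are sparse on all scales.
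\end{abstract}

\noindent{\em Key words:} Exclusion process, invariant measures, positive rates conjecture, phase transition, symmetry breaking, reliable cellular automata.

\medskip

\noindent{\em AMS Subject Classification:} 60K35 (Primary), 82C22, 82C26, 68Q80 (Secondary).

\section{Introduction and main results}

\subsection{Definition of the model}
\label{sec:model}

A one-dimensional particle system with a single conserved quantity is expected to have a one-parameter family of homogeneous stationary states. This is a theorem for the simple exclusion process~\cite[Ch.~VIII]{liggett}. For exclusion systems in which each particle has its own jump rates, Menshikov, Popov and Wade~\cite{mpw} found such a family, indexed by the speed of the particles, and studied which member the dynamics selects. We show that the one-parameter picture can fail when the rates respond to the nearby configuration, even if they are homogeneous and strictly positive.

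Let $[N]:=\{1,\ldots,N\}$ be the set of \emph{lanes}. Particles occupy sites of $\Z\times[N]$, with at most one per site. We write $\eta_x\subseteq[N]$ for the set of occupied lanes in \emph{column} $x\in\Z$, and $\xi_x:=|\eta_x|$ for its \emph{count}. A particle at $(x,\ell)$ jumps
\begin{itemize}
\item to each vacant site of column $x+1$ at rate $1$;
\item to each vacant site of column $x-1$ at rate $a$;
\item to each vacant site $(x,\ell')$ at rate $q(\eta_{x-1},\eta_x,\eta_{x+1};\ell,\ell')$.
\end{itemize}
The first two kinds of jump are \emph{horizontal}, and the third is a \emph{lane change}. The rates are bounded and of finite range, so they define a Feller process~\cite[Ch.~I]{liggett}. We impose two conditions.
\begin{description}
\item[(A$_0$)] The constant $a$ and all values of $q$ are strictly positive.
\item[(A$_1$)] The function $q$ is invariant under the reflection $\ell\mapsto N+1-\ell$ of the lanes.
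\end{description}
Under (A$_0$), the same process on a finite ring is irreducible once the number of particles is fixed. So there is no hidden conserved quantity and no kinetic constraint.

Let $\cI$ be the set of stationary probability measures, and $\cS$ the set of probability measures invariant under translations of $\Z$. Let $\nu_\rho$ be the law of a sequence of independent Binomial$(N,\rho)$ variables.

\begin{example}[Constant rates]
\label{ex:constant}
If $q$ is constant, we have an ordinary multilane exclusion process, and the Bernoulli product measure of density $\rho$ is stationary. For general $q$, the counts $\xi=(\xi_x)_{x\in\Z}$ form a Markov process whose law does not depend on $q$: a particle passes from column $x-1$ to column $x$ at rate
\begin{equation}
\label{eq:cx}
c_x:=\xi_{x-1}(N-\xi_x),
\end{equation}
and in the opposite direction at rate $a\xi_x(N-\xi_{x-1})$. Hence $\nu_\rho$ is stationary for $\xi$, whatever $q$ is.
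\end{example}

\subsection{Non-uniqueness and symmetry breaking}
\label{sec:results}

Fix $\eps\in(0,1/10)$. Let $A^+_\rho$ be the family of subsets of $[N]$ that differ from the set of the top $\lfloor\rho N\rfloor$ lanes in at most $\eps N/2$ lanes. Let $A^-_\rho$ be its mirror image. For $\rho\in[\eps,1-\eps]$ and $N$ large, these two families are disjoint.

\begin{theorem}[Two phases at each density]
\label{thm:main}
For every $\eps\in(0,1/10)$ there exist $N$, $a$ and $q$ satisfying {\rm(A$_0$)} and {\rm(A$_1$)} with the following property. For every $\rho\in[\eps,1-\eps]$ there are two distinct extreme points $\mu_\rho^+,\mu_\rho^-$ of $\cI\cap\cS$, mirror images of each other, under both of which $\xi$ has law $\nu_\rho$, and
\[
\mu_\rho^\pm\bigl(\eta_0\in A_\rho^\pm\bigr)\geq 1-\eps .
\]
\end{theorem}

The same process also has crystalline states, although the density is constant.

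\begin{theorem}[Broken translation invariance]
\label{thm:crystal}
For the process of Theorem~\ref{thm:main} there are an integer $Q\geq2$ and disjoint families $A_0,\ldots,A_{Q-1}$ of subsets of $[N]$ with the following property. For every $\rho\in[\eps,1-\eps]$ there is $\mu\in\cI$ under which $\xi$ has law $\nu_\rho$ and
\[
\mu\bigl(\eta_x\in A_{x\bmod Q}\bigr)\geq1-\eps,\text{ for all }x\in\Z .
\]
In particular, $\mu\notin\cS$.
\end{theorem}

Identifying $(x,\ell)$ with $Nx+\ell$ gives a statement about a single lane.

\begin{corollary}
\label{cor:single}
There is an exclusion process on $\Z$, with finite-range jump rates that are periodic in space and with every nearest-neighbour jump to a vacant site occurring at a positive rate, which has two distinct periodic stationary measures of almost sure density $\rho$ for every $\rho\in[\eps,1-\eps]$.
\end{corollary}

\begin{remark}[Scope]
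Our $q$ takes a large value $K$ on certain preferred lane changes and the small value $a$ on the others. The proof uses only that these rates are at least $K$ and at most $a$, respectively, so non-uniqueness persists on an open set of functions $q$. It does use the form of the horizontal rates. The number of lanes is very large, and the two phases carry the same total current. We do not settle the case of a single lane with fully translation-invariant rates.
\end{remark}

\subsection{Discussion and related literature}
\label{sec:literature}

The known mechanisms for phase transitions in one-dimensional conservative systems are reviewed by Evans~\cite{evans} and Sch\"utz~\cite{schutz}. They include open boundaries, defects or disorder in the particle rates~\cite{kf}, several conserved species~\cite{ekkm}, transitions of rate zero, and rates of unbounded range, as in condensing zero-range processes. The process of Theorem~\ref{thm:main} has none of these features, and we know of no earlier example of non-uniqueness in this class. For multilane exclusion with rates that do not depend on the configuration, invariant measures are studied by coupling in~\cite{abbs}.

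Without a conservation law, the statement that a one-dimensional finite-range system with positive rates is ergodic is the \emph{positive rates conjecture}~\cite{liggett}. It was refuted by G\'acs, in discrete time~\cite{gacs86} and in continuous time~\cite{gacs01}, following ideas of Cirel'son~\cite{cirelson} and Kurdyumov~\cite{kurdyumov}. See~\cite{gray} for an exposition, and~\cite{gm} for recent results in the positive direction.

One cannot obtain Theorem~\ref{thm:main} by storing the states of G\'acs's system in the columns and quoting his theorem. That theorem concerns noise for which the probability of faults throughout a space-time region is exponentially small in its \emph{area}. A full column stores no information. Under $\nu_\rho$, the probability that $L$ consecutive columns are full and remain so for time $L$ is at least $(\rho^N\re^{-2N^2})^L$, which is exponential only in the \emph{perimeter}. The fluctuations of a conserved density also have long-range correlations in time.

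Our proof has three parts. First, we give a short construction of an automaton whose reliability is a deterministic consequence of sparsity of the faults. Colonies, addresses, ages and self-simulation are due to Kurdyumov and G\'acs, and the hierarchy of errors is that of~\cite{gacs01,gray,drs}. That such an automaton can remember information is G\'acs's theorem. Our formulation differs in that wrongly aligned structures are decoded separately and affect each other only by erasures, so that no conflict between them has to be resolved. Second, we synchronize the automaton by the current. This resembles the waiting rule for asynchronous automata in~\cite{bs}, but conservation of particles makes our clock immune to faults. Third, we prove sparsity by a Feynman--Kac estimate of the kind used for hydrodynamic limits~\cite{kl}, applied on all scales and in the coordinates of the height function.

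\subsection{Outline of the paper}

Section~\ref{sec:automaton} constructs the automaton and contains no probability. Section~\ref{sec:rates} defines the rates $q$ and shows that the particles run the automaton, except at certain faults. Section~\ref{sec:sparse} shows that the faults are sparse and proves Theorems~\ref{thm:main} and~\ref{thm:crystal}.

\section{An automaton that tolerates erasures}
\label{sec:automaton}

\subsection{Systems of arrays}

Distances in the plane are in the maximum norm. Fix
\[
m:=10^4,\quad T:=2m,\quad w:=40m,\quad d:=5w .
\]
A large integer $Q>14d$ is chosen in Section~\ref{sec:rule}. Put $U:=Q^3$, $V:=TU$ and $\Lambda(x,t):=(Qx,Vt)$.

A \emph{rule} is a map $G:S^3\to S$, where $S$ is a finite set containing a symbol $0$, such that $G(0,0,0)=0$. An \emph{array} is a map $Y:\Z^2\to S$. The \emph{parents} of $(x,t)$ are the points $(x+j,t-1)$, $j=-1,0,1$. We say that $Y$ is \emph{exact} at $z$ if $Y(z)$ is $G$ applied to the values at the parents. It is \emph{sound} at $z$ if this is true after some of those values are replaced by $0$. In particular, $Y$ is sound wherever it vanishes.

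\begin{definition}[System]
\label{def:system}
A finite family of arrays $(Y_u)$ is a \emph{$G$-system with error set} $E\subseteq\Z^2$ if, for all $z\notin E$ and all $u$,
\begin{itemize}
\item[(S1)] $Y_u$ is sound at $z$;
\item[(S2)] $Y_u$ is exact at $z$, unless some $Y_{u'}$ with $u'\neq u$ is non-zero within distance $w$ of $z$.
\end{itemize}
Given a distinguished index $u_0$ and a reference array $I$, the system is \emph{perfect} at $z$ if $Y_{u_0}(z)=I(z)$ and $Y_u(z)=0$ for all $u\neq u_0$.
\end{definition}

For $z\in\Z^2$ let $\mathrm{Box}(z):=\Lambda z+[-wQ,wQ]\times[-wU,wU]$. For $E\subseteq\Z^2$ define
\begin{equation}
\label{eq:Estar}
E^*:=\{z\in\Z^2: E\cap\mathrm{Box}(z)\text{ has diameter at least }d\},
\end{equation}
and set $E_0:=E$ and $E_{k+1}:=E_k^*$. The aim of this section is the following result.

\begin{proposition}
\label{prop:automaton}
There exist $Q$, a rule $G$ and a nowhere zero array $I$, exact everywhere, with these properties.
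\begin{itemize}
\item[(i)] Each non-zero symbol has an \emph{address} in $\Z/Q\Z$, and $I(x,t)$ has address $x$.
\item[(ii)] Let a $G$-system with error set $E$ be perfect on $\{(x,t):t<-|x|\}$, and let $z\in\Z^2$. Suppose that, for every $k\geq0$, the set $E_k$ has no point within distance $wV$ of $\lfloor\Lambda^{-k}z\rfloor$. Then the system is perfect within distance $w$ of $z$.
\end{itemize}
\end{proposition}

\subsection{The rule}
\label{sec:rule}

We define a rule $F$ that simulates $G$ with redundancy, and arrange that $G$ simulates $F$.

\paragraph{Votes.}
Let $G$ be any rule. The \emph{electorate} of $p\in\Z^2$ is the square $p+\{0,\ldots,m-1\}^2$. Each point casts a \emph{vote}, an element of $S$, about each of the $m^2$ points to whose electorate it belongs. These votes form its \emph{ballot}. A state of $F$ is a table of ballots indexed by the pairs $(i,r)$ with $|i|\leq m$ and $|i|\leq r\leq3m$. The zero state is the table of zero ballots. At $(x,t)$, entry $(0,0)$ is the point's own ballot, and entry $(i,r)$ is intended as a copy of the ballot of $(x+i,t-r)$.

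The rule $F$ updates the table at $(x,t)$ as follows. If $r>|i|$, entry $(i,r)$ is copied from entry $(i,r-1)$ at $(x,t-1)$. If $r=|i|>0$, it is copied from entry $(i-\sgn i,r-1)$ at $(x+\sgn i,t-1)$. Thus each copy follows a \emph{route} that is first diagonal and then vertical. Next the point votes. To vote about $p$, it inspects, for $j=-1,0,1$, its copies of the $m^2$ votes about $p+(j,-T)$; these are all in its table. Its \emph{estimate} $s_j$ is the symbol that occurs in more than $3/4$ of these copies, or $0$ if there is none. Its vote is $G(s_{-1},s_0,s_1)$.

\paragraph{Colonies.}
Next we define a rule $P$ that depends on the \emph{address} $x\bmod Q$ and the \emph{age} $t\bmod U$ of the point being updated. \emph{Block} $i$ is the interval $Qi+\{0,\ldots,Q-1\}$. The \emph{content} of a point may always be $0$. The rule involves a Turing machine $M$.
\begin{itemize}
\item At age $0$, a non-zero content is a \emph{bit}, $\circ$ or $\bullet$.
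\item At ages $1,\ldots,Q$, the content is a triple indexed by $j=-1,0,1$, each component being a bit or $0$. The triple $(0,0,0)$ is identified with $0$. Component $j$ is copied from component $j$ at $(x+j,t-1)$, where a content of age $0$ counts as three equal components. So at age $Q$ a block holds three \emph{tracks}, copied from itself and the two adjacent blocks.
\item At ages $Q+1,\ldots,U-1,0$, parents outside the block are ignored, and the result is $0$ if any other parent is $0$. Otherwise the block acts as the tape of $M$. At age $Q+1$ the tape is initialized with the three tracks, end markers, the head at address $0$, and a further track holding a description of $M$. Each subsequent age performs one step of $M$, and the content is non-zero. Finally, at age $0$, each point takes the symbol $\circ$, $\bullet$ or $0$ found on an output track.
\end{itemize}
Tape configurations that cannot occur in a run of $M$ are updated in any fixed way.

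\paragraph{Stamps.}
The non-zero symbols of $G$ consist of a \emph{stamp}, which is an address and an age, together with a non-zero content of that age. If its inputs are not all $0$, then $G$ takes the leftmost non-zero input, and infers from its stamp what the stamps of the output and of the other inputs should be. It replaces by $0$ any input with a different stamp, applies $P$, and attaches the stamp to the result if this is non-zero.

\paragraph{The choice of $M$.}
For any $M$ and $Q$ we have now defined $P$, $G$ and $F$. For fixed $M$, a state of $F$ is specified by $O(\log Q)$ binary digits, and we pad these to a string of $Q$ bits, its \emph{code}. A string of length $Q$ \emph{reads as} the non-zero state of which it is the code, and as $0$ if there is no such state. In particular, any string containing a $0$ reads as $0$.

Let $M$ be the following machine. It measures the length $Q$ of its tape and reads the description of a machine $M'$ from the fourth track. It reads the three tracks as states $s_{-1},s_0,s_1$ of the rule $F$ built from $M'$ and $Q$, and computes $F(s_{-1},s_0,s_1)$. It writes on the output track the code of the result, or a string of zeros if the result is $0$. This definition is not circular, because $M'$ is an input. Evaluating $F$ requires only copying, counting, arithmetic modulo $Q$ and $U$, and single steps of $M'$. So for $M'=M$ and $Q$ large, the computation fits on the tape and takes $O(Q^2)$ steps. We fix such a $Q$, for which it ends before age $U-1$.

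\subsection{Decoding the colonies}

Let $(Y_u)$ be a $G$-system with error set $E$. For $v=(u,\alpha)$, with $\alpha\in\{0,\ldots,Q-1\}\times\{0,\ldots,U-1\}$, let $Y_v(z)$ be the content of $Y_u(z+\alpha)$ if that symbol is stamped with the address and age of $z$, and $0$ otherwise. Each non-zero value of $Y_u$ belongs to exactly one $Y_v$. By the definition of $G$, the array $Y_v$ is sound for $P$ at $z$ whenever $z+\alpha\notin E$. It is also exact there, unless another $Y_{v'}$ is non-zero within distance $w$, with distances measured before the shifts by $\alpha$.

Let $Z_v(i,n)$ be what $Y_v$ reads as on block $i$ at time $nU$. Put $\pi(x,t):=(x/Q,t/U)$, and call a point of $\Z^2$ \emph{disturbed} if it is within distance $10$ of $\pi(E)$.

\begin{lemma}
\label{lem:colonies}
\begin{itemize}
\item[(i)] Suppose that $Y_u(z)\neq0$ belongs to $Y_v$, and that $\pi(E)$ has no point within distance $3$ of $\pi(z)$. Then $Z_v$ is non-zero somewhere within distance $4$ of $\pi(z)$.
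\item[(ii)] At an undisturbed point $p$, each $Z_v$ is sound for $F$. It is exact if all other $Z_{v'}$ vanish within distance $10$ of $p$.
\item[(iii)] Suppose that $\{z\in E:|\pi(z)-(i,n)|\leq10\}$ has diameter less than $d$. If $Z_v(i,n)\neq0$, then $Z_v(i',n')\neq0$ for some $|i'-i|\leq2$ and $n'\in\{n-1,n-2\}$.
\end{itemize}
\end{lemma}

\begin{proof}
We work in the coordinates of $Y_v$. The shift by $\alpha$ moves $\pi$ by less than $1$, which the stated radii allow for. We make two observations.

(a) Let $Y_v$ be non-zero at a point of block $i$ at time $nU$. Suppose it is sound throughout the backward cone of that point, within blocks $i-1,i,i+1$ and at times after $(n-1)U$. At ages above $Q$, a sound non-zero point has all its parents in the block non-zero, and is exact. The cone covers the block at age $Q$, so the value at our point is the true output of $M$ on the tracks held at that age. Each entry of a track is either correctly copied or $0$. Hence track $j$ reads as some $s_j\in\{Z_v(i+j,n-1),0\}$, and our point holds the appropriate bit of the code of $F(s_{-1},s_0,s_1)\neq0$. In particular, some $Z_v(i+j,n-1)$ is non-zero.

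(b) From a non-zero point at a time in $((n-1)U,nU]$, descend vertically while the age exceeds $Q$, and then follow the straight line of a non-zero component of the triple. There are three possible paths. Unless the path meets an error, it ends at a non-zero point at time $(n-1)U$, at horizontal distance at most $Q$.

Part (i) follows from (b) and then (a). Soundness in (ii) follows from (a). Under the further hypothesis of (ii), part (i) shows that all other $Y_{v'}$ vanish within distance $w$ of blocks $i-1,i,i+1$ during $((n-1)U,nU]$, where $p=(i,n)$. So $Y_v$ is exact there and the tracks are true copies. If some $Z_v(i+j,n-1)$ is non-zero, then the whole block is non-zero at age $Q$, and $M$ computes $F$. Otherwise soundness gives $Z_v(i,n)=0$, which is again the exact value.

For (iii), the relevant errors lie in a $d\times d$ square. If none of them is later than $(n-1)U$, apply (a). Otherwise they are all later than $(n-1)U-d$. All $Q$ points of block $i$ are non-zero at time $nU$, and the square meets the paths in (b) from at most $5d$ of them. So at least $(Q-5d)/3>3d$ distinct points of blocks $i-1,i,i+1$ are non-zero at time $(n-1)U$. At most $3d$ of these have an error from the square in their backward cone. Apply (a) to one of the others.
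\end{proof}

\subsection{Decoding the votes}

For $\tau\in\{0,\ldots,T-1\}$, let $Y^*_{v,\tau}(y,n)$ be the symbol for which more than half of the electorate of $(y,\tau+Tn)$ votes in $Z_v$, or $0$ if there is none. We call $(Y^*_{v,\tau})$ the \emph{decoded} family.

\begin{lemma}
\label{lem:votes}
The decoded family is a $G$-system with error set $E^*$.
\end{lemma}

\begin{proof}
Fix $z^*=(y,n)\notin E^*$ and put $o:=(y,Tn)$. Every point used below is within distance $30m$ of $o$. By~\eqref{eq:Estar}, the disturbed points in this region lie in a $22\times22$ square. Call a point \emph{clear} if its vertical line misses this square. Fewer than $1/16$ of the members of an electorate fail to be clear. A route that ends at a clear point can meet the square only on its diagonal part. So, of the routes from an electorate to a given clear point, at most $2\cdot22^2m<m^2/8$ are disturbed. By Lemma~\ref{lem:colonies}(ii), an undisturbed route delivers either the true vote or $0$.

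\emph{Soundness.} If a clear point has an estimate $s\neq0$, then more than $3/4-1/8>1/2$ of the true votes equal $s$, so $s$ is the decoded value. If $Y^*_{v,\tau}(z^*)\neq0$, then some clear point voted for this value. That vote is $G$ applied to three estimates, each of which is the decoded value at a parent of $z^*$ or $0$. This proves (S1).

\emph{The origin of non-zero states.} We claim that
\begin{equation}
\label{eq:origin}
\begin{gathered}
\text{if $Z_v(p)\neq0$ for some $|p-o|\leq16m$,}\\
\text{then some $Y^*_{v,\tau}$ is non-zero within distance $w$ of $z^*$.}
\end{gathered}
\end{equation}
Follow a non-zero entry of the table at $p$ back along its route. We reach either a disturbed point with non-zero state, or an undisturbed point with a non-zero ballot, and hence with a non-zero estimate. In the second case, follow back the more than $3m^2/4$ copies that support this estimate. Either one of them leads to a disturbed point with non-zero state, or all are true votes and we have found a non-zero decoded value. This search moves a distance at most $6m$. If it stops at a disturbed point, then at most $22$ applications of Lemma~\ref{lem:colonies}(iii) give a non-zero point, within distance $50$, that is earlier than the whole square. A second search from there meets no disturbed point. This proves~\eqref{eq:origin}.

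\emph{Exactness.} Suppose that all members of the decoded family other than $Y^*_{v,\tau}$ vanish within distance $w$ of $z^*$. By~\eqref{eq:origin} and Lemma~\ref{lem:colonies}(ii), $Z_v$ is exact at all undisturbed points within distance $15m$ of $o$. So undisturbed routes deliver the true votes.

Call $(y',n')$ \emph{firm} if at least $15/16$ of the electorate of $(y',\tau+Tn')$ votes for $Y^*_{v,\tau}(y',n')$. If the three parents of $(y',n')$ are firm, then every clear voter has the right estimates, because $15/16-1/8>3/4$. In that case $(y',n')$ is firm, and $Y^*_{v,\tau}$ is exact there.

The votes about row $n'$, and the routes on which they depend, occupy the times from $\tau+T(n'-1)$ to $\tau+Tn'+m-1$. The intervals for $n'=n-3$ and $n'=n-1$ are more than $22$ apart, so one of them misses the square. For that $n'$ and $|y'-y|\leq3$, all voters about $(y',n')$ receive the same information and vote unanimously. These points are therefore firm. Induction on the row gives exactness at $z^*$, which proves (S2).
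\end{proof}

\subsection{Iteration}

We first construct the reference array. Given a nowhere zero array $I^*$, let the whole electorate of $(y,Tn)$ vote for $I^*(y,n)$, let all other votes be $0$, and fill the tables with true copies. The resulting array $Z$ is nowhere zero, because each table spans more than $T$ times. Write the code of $Z(i,n)$ on block $i$ at time $nU$, fill in the other times by $P$, and attach stamps. Call the result $\Gamma(I^*)$. It is nowhere zero. Decoding it gives $I^*$ for $\alpha=0$, $\tau=0$, and the zero array for all other $(\alpha,\tau)$.

The map $\Gamma$ is continuous in the product topology. If $I^*$ is exact on the rows $|t|\leq L$, then $\Gamma(I^*)$ is exact on the rows $|t|\leq V(L-1)$. Moreover, any $\Gamma(I^*)$ is exact on rows $1,\ldots,U-1$, so a translate $J$ of it is exact on the rows $|t|\leq2$. Choose a subsequence of $j\to\infty$ along which $\Gamma^{j-k}(J)$ converges for every $k\geq0$, and call the limit $I_k$. Each $I_k$ is nowhere zero and exact everywhere, and $I_k=\Gamma(I_{k+1})$. We take $I:=I_0$.

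Starting from a $G$-system with error set $E$, Lemma~\ref{lem:votes} yields for every $k$ a $G$-system with error set $E_k$, which we call \emph{level} $k$. Its reference array is $I_k$, and its distinguished index is obtained by taking $\alpha=0$ and $\tau=0$ at each step.

\begin{lemma}
\label{lem:down}
Let $z^*=\lfloor\Lambda^{-1}z\rfloor$. If $E_k\cap\mathrm{Box}(z^*)=\emptyset$ and level $k+1$ is perfect within distance $w$ of $z^*$, then level $k$ is perfect at $z$.
\end{lemma}

\begin{proof}
Use the notation of the last proof, with $v_0:=(u_0,0)$. Now there are no disturbed points, and $|\pi(z)-o|\leq2m$. By~\eqref{eq:origin}, all $Z_v$ with $v\neq v_0$ vanish within distance $16m$ of $o$, and so $Z_{v_0}$ is exact within distance $15m$. Hence every electorate that comes within distance $6m$ of $o$ is unanimous, and its votes equal the decoded value. So within distance $3m$ of $o$, the array $Z_{v_0}$ agrees with the array $Z$ used to define $\Gamma(I_{k+1})$.

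By Lemma~\ref{lem:colonies}(i), all $Y_v$ with $v\neq v_0$ vanish wherever $\pi$ is within distance $5$ of $\pi(z)$, and so $Y_{v_0}$ is exact near $z$. Since $Z$ is nowhere zero, $Y_{v_0}$ holds the codes of $Z$ on the block of $z$ and its two neighbours at the last multiple of $U$ not after $z$. These determine its value at $z$, so $Y_{u_0}(z)=I_k(z)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:automaton}]
Part (i) holds by construction. For (ii), put $z_k:=\lfloor\Lambda^{-k}z\rfloor$. The values of level $k$ at a point $p$ depend only on those of level $0$ in $\Lambda^k(p+[-2w,2w]^2)$. Since $V>Q$, it follows that for large $k$, level $k$ is perfect on the strip $|x|\leq20w$, $-4w\leq t\leq-3w$. Also $|z_k|\leq1$ for large $k$.

By hypothesis, there are then no errors of level $k$ in the triangle $t>-3w$, $|x|+t+3w\leq20w$. By (S1), the undistinguished arrays vanish on this triangle. By (S2), the distinguished array is exact, and so equals $I_k$, on the smaller triangle with $18w$ in place of $20w$. Thus level $k$ is perfect within distance $2w$ of $z_k$. Lemma~\ref{lem:down} carries this statement from $k$ to $k-1$, and so on down to level $0$.
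\end{proof}

\section{The lane-changing rates}
\label{sec:rates}

\subsection{Storing a register in a column}

From now on $G$, $S$ and $I$ are fixed, and $N$ is large and even. Call a count $n$ \emph{moderate} if $\eps N/4\leq n\leq(1-\eps/4)N$. Let
\[
\cR:=\{+,-\}\times\Z/3\Z\times\Z/N\Z\times S\times S .
\]
The components of $s=(\sigma,e,\kappa,v',v)\in\cR$ are its \emph{sign}, \emph{residue}, \emph{counter}, \emph{old symbol} and \emph{new symbol}.

\begin{lemma}
\label{lem:code}
For $N$ large, one can give some of the subsets of $[N]$ a \emph{value} in $\cR$, and choose a set $W(n,s)$ of size $n$ for each moderate $n$ and each $s\in\cR$, so that the following hold.
\begin{itemize}
\item[(i)] Reflection of the lanes acts on values, and on the sets $W(n,s)$, by changing the sign.
\item[(ii)] The set $W(n,s)$, and every set that differs from it in one lane, has value $s$.
\item[(iii)] For any $s'$, a set of moderate size $n$ and value $s$ can be turned into $W(n,s')$ by lane changes, passing only through sets of value $s$ or $s'$.
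\item[(iv)] If $s$ has sign $+$, then $W(n,s)$ differs from the top $n$ lanes in $O(\log N)$ lanes.
\end{itemize}
\end{lemma}

\begin{proof}
Write $s$ with $O(\log N)$ binary digits, one of which is the sign. To store a digit we reserve two groups of four lanes. The digit is read by asking which group has more particles, and is unreadable if they tie. For a sign digit the two groups are mirror images. For any other digit each group is its own mirror image.

Reserve lanes for two records of $s$ and one selector digit. The value of a set is the record indicated by the selector, provided that the selector and that record are readable and represent an element of $\cR$. In $W(n,s)$ both records equal $s$, the selector indicates the first, and for each digit one group is full and the other empty. The remaining particles fill the highest unreserved lanes if the sign is $+$, and the lowest if it is $-$. This gives (i), (ii) and (iv).

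Since $n$ is moderate, the unreserved lanes always contain both particles and vacancies. By exchanges with them, a digit can be brought to occupancies $(4,0)$ without changing its reading. It can be reversed without a tie by passing from $(2,1)$ to $(1,2)$. For (iii), write $s'$ in the unselected record, reverse the selector, write $s'$ in the other record, set the selector to the first record, and arrange the remaining particles.
\end{proof}

\subsection{Preferred lane changes}

A column is \emph{active} if it has a value with $(v',v)\neq(0,0)$. Suppose that column $x$ has a moderate count and value $s=(\sigma,e,\kappa,v',v)$. Its \emph{target} $s'$ is obtained from $s$ by replacing $e$ with $\xi_x\bmod3$. If $\xi_x\equiv e+1\pmod 3$, which indicates that a particle has arrived, we also make the following changes.
\begin{itemize}
\item Each active column among $x-1,x,x+1$ makes a \emph{proposal}, consisting of its sign and a number modulo $N$. The number is its counter minus $\xi_{x-1}$ for column $x-1$, its counter plus $1$ for column $x$, and its counter plus $\xi_x$ for column $x+1$.
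\item If column $x$ is active, it adopts its own proposal as its sign and counter. Otherwise it adopts the leftmost proposal with number $0$, if there is one.
\item If a proposal with number $0$ is adopted, then $(v',v)$ is replaced by $(v,G(v_-,v,v_+))$. Here $v_-$ is the old symbol of column $x-1$ if that column made the adopted proposal, and $0$ otherwise. Likewise $v_+$ is the new symbol of column $x+1$, or $0$.
\end{itemize}
A lane change in column $x$ is \emph{preferred} if it reduces the number of lane changes needed to reach $W(\xi_x,s')$ through sets of value $s$ or $s'$. In a column with a moderate count and no value, a lane change is preferred if it reduces the number needed to reach a set with a value. No other lane change is preferred. We set
\[
q:=K\text{ for preferred lane changes},\qquad q:=a\text{ for the others}.
\]
The parameters are chosen in this order: $N$ large, then $a\leq N^{-3}$ small and $K$ large. Conditions (A$_0$) and (A$_1$) hold.

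A column is \emph{settled} if it equals $W(\xi_x,s)$ for some $s$ with residue $\xi_x\bmod 3$. An unsettled column with a moderate count always has a preferred lane change. A \emph{kick} is a horizontal jump or a non-preferred lane change. It is \emph{near} $x$ if it involves a column within distance $3$ of $x$. Each kick is near at most $8$ columns, and kicks near $x$ occur at total rate at most $23N^2$.

Between kicks that involve it, a column changes its value at most twice: once to acquire a value and once to attain its target. As long as its value and those of its neighbours stay fixed, it makes at most $2^N$ preferred lane changes. Consequently,
\begin{equation}
\label{eq:settle}
\begin{gathered}
\text{between consecutive kicks near $x$, the columns within distance $2$ of $x$}\\
\text{make at most $35\cdot2^N$ preferred lane changes.}
\end{gathered}
\end{equation}

\subsection{The current as a clock}

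Fix $\rho\in[\eps,1-\eps]$, and let $\xi(0)$ have law $\nu_\rho$. Define the \emph{heights} $g_x(t)$ by $g_0(0)=0$ and $g_x-g_{x+1}=\xi_x$, with $g_x$ increasing by one when a particle jumps from column $x-1$ to column $x$, and decreasing by one at the reverse jump. Note that $|g_{x+1}-g_x|\leq N$.

Initially, each column with a moderate count is settled, with sign $+$, counter $g_x(0)\bmod N$, and symbols $(I(x,n-1),I(x,n))$, where $n=\lfloor g_x(0)/N\rfloor$. The other columns are arranged in any fixed way.

Say that $x$ is \emph{regular} if $|\xi_{x'}/N-\rho|\leq\eps/2$ for all $|x'-x|\leq3$.

\begin{definition}[Fault]
The pair $(x,t)$ is a \emph{fault} if a kick near $x$ occurs at time $t$, unless this kick is a jump to the right and, just before it, $x$ is regular and all columns within distance $2$ of $x$ are settled. The \emph{location} of the fault is $(x,g_x(t-))$.
\end{definition}

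Let $E$ be the set of $(x,n)\in\Z^2$ such that some fault has location $(x,h)$ with $|h-nN|\leq10N$. Each fault accounts for at most $21$ points of $E$.

Suppose that $g_0(t)\to\infty$. For $u=(\sigma,\theta)\in\{+,-\}\times\{0,\ldots,N-1\}$ we define an array $Y_u$, and we take $u_0:=(+,0)$. If $\theta+nN\leq g_x(0)$, put $Y_u(x,n):=I(x,n)$ when $u=u_0$, and $Y_u(x,n):=0$ otherwise. If $\theta+nN>g_x(0)$, consider the first time at which $g_x=\theta+nN$. If at that time column $x$ has a target with sign $\sigma$ and counter $0$, let $Y_u(x,n)$ be the new symbol of the target. If not, put $Y_u(x,n):=0$. Thus one row of the array is computed by every $N$th particle of the current.

\begin{lemma}
\label{lem:clock}
The family $(Y_u)$ is a $G$-system with error set $E$, and is perfect on $\{(x,n):n<-|x|\}$. Moreover, let $n=\lfloor g_x(t)/N\rfloor+1$. Suppose that $(x,n)\notin E$, that the system is perfect within distance $w$ of $(x,n)$, and that column $x$ is settled at time $t$. Then it has sign $+$ and new symbol $I(x,n-1)$.
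\end{lemma}

\begin{proof}
Perfection on the stated set follows from $g_x(0)\geq-N|x|$. Fix $(x,n)\notin E$ and $u=(\sigma,\theta)$. If $\theta+nN\leq g_x(0)$, then the same inequality holds at the three parents, so $Y_u$ is exact at $(x,n)$. Otherwise, let $t_0$ be the first time at which $g_x\geq(n-10)N$, and $t_1$ the first time at which $g_x=\theta+nN$.

Since $(x,n)\notin E$, there is no fault at $x$ during $(t_0,t_1]$. So in this interval every kick near $x$ is a jump to the right, and finds the columns within distance $2$ settled. By Lemma~\ref{lem:code}(ii), the jump changes no value among these columns. The column that loses the particle changes only its residue. Hence, if the particle enters $x'\in\{x-1,x,x+1\}$, the target of column $x'$ stays fixed until it is attained, and this happens before the next kick near $x$. We may therefore treat these three columns as attaining their targets at the moment of each jump.

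Say that an active column $x'$ \emph{belongs to} $u'=(\sigma',\theta')$ if it has sign $\sigma'$ and counter $g_{x'}-\theta'\bmod N$. Its \emph{$u'$-content} is its pair of symbols if it belongs to $u'$; otherwise, and for inactive columns, the $u'$-content is $(0,0)$. When a particle enters column $x'$, the proposal of any column belonging to $u'$ is $(\sigma',g_{x'}-\theta')$. It follows that the $u'$-content of column $x'$ changes only when $g_{x'}$ reaches a value $\theta'+n'N$. At that moment its second symbol moves to first place, and $Y_{u'}(x',n')$ takes second place. Thus, for $|x'-x|\leq1$ and every $u'$,
\begin{equation}
\label{eq:content}
\text{the $u'$-content of $x'$ is }\bigl(Y_{u'}(x',n'-1),Y_{u'}(x',n')\bigr),\quad n'=\lfloor(g_{x'}-\theta')/N\rfloor .
\end{equation}
If $t_0=0$, this holds throughout, by the initial condition. If $t_0>0$, it holds as soon as $n'\geq n-7$, because $g_{x'}\leq(n-9)N$ up to time $t_0$.

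Now consider the jump at time $t_1$. The counts lie strictly between $0$ and $N$, so in~\eqref{eq:content} with $u'=u$ we have $n'=n$ for column $x-1$. We have $n'=n-1$ for column $x+1$, and for column $x$ before its update. If the proposal $(\sigma,0)$ is adopted, then the arguments of $G$ are the values of $Y_u$ at the parents of $(x,n)$, so $Y_u$ is exact there. If not, then $Y_u(x,n)=0$, which is sound. In this case either none of the three columns is active, and then $0$ is the exact value, or one of them belongs to some $u'\neq u$, and then~\eqref{eq:content} shows that $Y_{u'}$ is non-zero within distance $4$. This proves (S1) and (S2).

For the last statement take $u=u_0$. Since $(x,n)\notin E$, the height $g_x$ never steps down from $nN$, so $t_0\leq t<t_1$. By~\eqref{eq:content}, the $u_0$-content of column $x$ at time $t$ is $(I(x,n-2),I(x,n-1))$, which is non-zero.
\end{proof}

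\section{Sparsity of the faults}
\label{sec:sparse}

In this section $c,C>0$ are constants that depend only on $\eps$ and the automaton, and may change from line to line. All estimates are uniform in $\rho\in[\eps,1-\eps]$.

\subsection{Density fluctuations}

Call $x$ \emph{$0$-typical} if it is regular. For $j\geq1$, call $x$ \emph{$j$-typical} if the average of $\xi_{x'}/N$ over $x'\in\Delta_j(x):=[x-2^{j+1},x+2^{j+1}]$ is within $\eps/(2j+2)$ of $\rho$. The \emph{order} of a fault $(x,t)$ is the least $j\geq0$ for which $x$ is $j$-typical or $(j+1)$-typical just before $t$, or $\infty$ if there is none. Put
\[
L_j:=N2^j,\qquad p_j:=14\exp(-c\sqrt{L_j}) .
\]
We use Hoeffding's inequality, which holds for sampling with or without replacement~\cite{hoeffding}. The tolerances for $j$ and $j+1$ differ by $\eps/(2(j+1)(j+2))$. So, for small enough $c$, the $\nu_\rho$-probability that $x$ is not $j$-typical is at most $p_j$. The same bound holds conditionally on any total count in $\Delta_{j+1}(x)$ that makes $x$ $(j+1)$-typical.

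We also use a standard consequence of the exponential martingales. If $X$ is a counting process with jumps of size at most $8$ and continuous compensator $A$, then at any fixed time each of the inequalities
\begin{equation}
\label{eq:comp}
X\leq2A+8y,\qquad A\leq2X+16y
\end{equation}
fails with probability at most $\re^{-y}$. Indeed, $\exp((X-2A)/8)$ and $\exp((A-2X)/16)$ are supermartingales.

Fix a column $x_0$, a time window $[t_-,t_+]$ and a number $H\geq1$. In this subsection and the next, heights are measured from $g_{x_0}(t_-)$, and all integrals and counts are taken over the window. For $y\geq1$, call a statement \emph{$y$-likely} if the probability that it fails and $|g_{x_0}(t_+)|\leq H$ is at most $CH\re^{-y}$.

Let $B\subset\Z^2$ be finite. Let $J(B)$ be the number of horizontal jumps that move some $g_x$ between $h$ and $h+1$, in either direction, with $(x,h)\in B$. Recalling~\eqref{eq:cx}, put
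\begin{align*}
R(B)&:=\int\sum_x\ind{(x,g_x)\in B}\,c_x\,\ud t,\\
\Theta_j(B)&:=\int\sum_x\ind{(x,g_x)\in B,\ x\text{ is $(j+1)$-typical but not $j$-typical}}\,\ud t .
\end{align*}
Write $B^{j}$ for the set of lattice points within distance $9L_j$ of $B$, so that $|B^j|\leq CL_j^2|B|$.

\begin{lemma}
\label{lem:fk}
For $N$ large, each of the following is $y$-likely, for all $B$ and all $j\geq0$:
\[
J(B)\leq2|B|+2y,\qquad R(B)\leq4|B|+20y,\qquad\Theta_j(B)\leq4p_jR(B^j)+L_j^5y .
\]
\end{lemma}

\begin{proof}
These quantities depend only on the heights. By finite speed of propagation, it suffices to prove the bounds with $\Z$ replaced by an arbitrarily large ring. Then $g$ is a Markov chain with bounded rates on a countable space. It has the invariant measure $\lambda$, the product of counting measure for $g_{x_0}$ and $\nu_\rho$ for $\xi$. Let $g^x$ be $g$ with $g_x$ increased by one. The flow under $\lambda$ from $g^x$ to $g$ is $a$ times the flow from $g$ to $g^x$. Set
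\[
\cE(f):=\sum_x\int c_x\,\bigl(f(g^x)-f(g)\bigr)^2\,\ud\lambda .
\]

Give weight $\omega_x^+(g)$ to the jump $g\to g^x$ and weight $\omega_x^-(g)$ to its reverse, and let $\varphi$ be a bounded function. Let $\Phi$ be the sum of the weights of the jumps in the window, plus $\int\varphi\,\ud t$. The Feynman--Kac semigroup associated with $\re^\Phi$ has a bounded generator $\cL$ on $\ell^2(\lambda)$, and
\[
\langle f,\cL f\rangle=-\tfrac{1+a}{2}\cE(f)+\sum_x\int c_x\bigl(\re^{\omega_x^+}-1+a(\re^{\omega^-_x}-1)\bigr)f(g)f(g^x)\,\ud\lambda+\int\varphi f^2\,\ud\lambda .
\]
If this is non-positive for all $f\geq0$, then the semigroup contracts non-negative functions. Pairing the indicators of $\{g_{x_0}=0\}$ and $\{|g_{x_0}|\leq H\}$ then gives
\[
\IE\bigl[\re^\Phi;\,|g_{x_0}(t_+)|\leq H\bigr]\leq\sqrt{2H+1},
\]
so $\Phi\leq y$ is $y$-likely.

For the first bound take $\varphi=0$, with $\omega^+_x=-1/2$ and $\omega_x^-=3/2$ when $(x,g_x)\in B$, and zero weights otherwise. The form is non-positive because $a\leq1/10$. The net number of upward crossings at any one location is at most $1$, so $\Phi\geq J(B)/2-|B|$. The second bound follows from the first and~\eqref{eq:comp}, since $R(B)$ is the compensator of the number of right jumps counted in $J(B)$.

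For the third bound, fix $x$ and put $\Delta:=\Delta_{j+1}(x)$. Divide the state space into \emph{classes}, within which the heights vary only by jumps inside $\Delta$. On a class, the counts in $\Delta$ are those of a uniformly random subset of $\Delta\times[N]$ of a given size. The spectral gap of symmetric exclusion on a connected graph with unit rates equals that of the random walk~\cite{clr}, and so is at least the inverse square of the number of vertices. Hence, with means and variances taken on the class,
\[
\Var f\leq(9L_j)^2\cE_\Delta(f),\qquad\cE_\Delta(f):=\sum_{x':\,x'-1,x'\in\Delta}\IE\bigl[c_{x'}(f(g^{x'})-f(g))^2\bigr].
\]
Consider a class on which $x$ is $(j+1)$-typical, and let $\chi$ be the indicator that $x$ is not $j$-typical. Then $\IE\chi\leq p_j\leq1$, $\IE c_x\geq1$ and $c_x\leq N^2$. Therefore
\begin{align*}
\IE[\chi f^2]&\leq2\Var f+2p_j(\IE f)^2\IE c_x\leq4p_j\IE[c_xf^2]+6N^2\Var f .
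\end{align*}
If $(x,g_x)\in B$ somewhere on the class, then $(x,g_x)\in B^j$ on the whole class. Now sum over classes and over $x$. Each bond lies in at most $9\cdot2^j$ of the intervals $\Delta$. Writing $\Theta_j(B)-4p_jR(B^j)=\int\psi\,\ud t$, we obtain
\[
\int\psi f^2\,\ud\lambda\leq CL_j^4\,\cE(f).
\]
So for $N$ large, the form with $\varphi=L_j^{-5}\psi$ and zero weights is non-positive.
\end{proof}

\subsection{Counting faults}

Let $D_j(B)$ be the number of faults of order $j$ that occur in the window and have location in $B$.

\begin{lemma}
\label{lem:count}
If $N$ is large, and then $a$ is small and $K$ is large, the bound
\[
D_j(B)\leq L_j^8\,(p_j|B|+y)
\]
is $y$-likely, for all $B$ and all $j\geq0$.
\end{lemma}

\begin{proof}
The faults of order $j$ at irregular points have compensator at most $23N^2\Theta_j(B)$. By~\eqref{eq:comp} and Lemma~\ref{lem:fk}, it is $y$-likely that their number is at most $CL_j^7(p_j|B|+y)$.

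The faults at regular points have order $0$; let $D$ be their number. Let $\Theta$ be the time integral of the number of regular $x$ with $(x,g_x)\in B$ and an unsettled column within distance $2$. Since $c_x\geq1$ when $x$ is regular, $D$ has compensator at most $23N^2(aR(B)+\Theta)$.

Let $X$ count the pairs $(x,t)$ such that $x$ is regular, $(x,g_x)\in B$, and a preferred lane change occurs within distance $2$ of $x$ at time $t$. Its compensator is at least $K\Theta$. For each $x$, cut the window at the kicks near $x$. A piece that contributes to $X$ ends at $t_+$, or at a horizontal jump counted in $J(B^0)$, or at a fault counted in $D$. So~\eqref{eq:settle} gives
\[
X\leq35\cdot2^N\bigl(|B|+8J(B^0)+D\bigr).
\]
By~\eqref{eq:comp} and Lemma~\ref{lem:fk}, it is $y$-likely that
\[
D\leq8y+CN^4\bigl(a+2^N/K\bigr)(|B|+y+D).
\]
For $a$ small and $K$ large, this implies $D\leq p_0|B|+20y$.
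\end{proof}

The same argument gives a bound in expectation. By~\eqref{eq:settle}, in a window of length $s$,
\begin{equation}
\label{eq:unsettled}
\IE\bigl[\text{time with $x$ regular and a column within distance $2$ unsettled}\bigr]\leq\frac{35\cdot2^N(1+23N^2s)}{K}.
\end{equation}
Hence, for fixed $N$ and $s$, the expected number of faults at a regular $x$ in such a window tends to $0$ as $a\to0$ and $K\to\infty$.

\subsection{The hierarchy of errors}

Fix a column $x_0$ and a time $t\geq0$. Let $\Omega$ be the event that, for all $s\geq0$,
\begin{equation}
\label{eq:Omega}
s-2\leq g_{x_0}(t+s)-g_{x_0}(t)\leq N^3(s+1),
\end{equation}
and that the same bounds hold for $g_{x_0}(t)-g_{x_0}(t-s)$ whenever $s\leq t$.

\begin{lemma}
\label{lem:Omega}
The probability of $\Omega$ tends to $1$ as $N\to\infty$, uniformly in $x_0$, $t$ and $a\leq N^{-3}$.
\end{lemma}

\begin{proof}
Extend $\xi$ to a stationary process on the whole time axis. Let $f_i$ and $b_i$ be the numbers of upward and downward steps of $g_{x_0}$ in the $i$th unit time interval after $t$. The bounds~\eqref{eq:Omega} hold if, for all $n\geq1$,
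\[
\sum_{i=1}^n\bigl(2\cdot\ind{f_i\leq1}+b_i\bigr)\leq n\quad\text{and}\quad\sum_{i=1}^nf_i\leq N^3n .
\]
By the maximal ergodic inequality, this fails with probability at most $\IE[2\cdot\ind{f_1\leq1}+b_1+N^{-3}f_1]$. We have $\IE b_1\leq aN^2$ and $\IE f_1\leq N^2$. Also, $c_{x_0}\geq\eps^2N^2/4$ with probability tending to $1$, so by stationarity and~\eqref{eq:comp}, $f_1\geq2$ with probability tending to $1$. The backward direction is the same.
\end{proof}

\begin{proposition}
\label{prop:sparse}
Let $N$ be large, and then $a$ small and $K$ large. For all $\rho$, $x_0$ and $t$, the following holds with probability at least $1-\eps/4$. The event $\Omega$ occurs and, with $z:=(x_0,\lfloor g_{x_0}(t)/N\rfloor+1)$, for every $k\geq0$ the set $E_k$ has no point within distance $wV$ of $\lfloor\Lambda^{-k}z\rfloor$.
\end{proposition}

\begin{proof}
We work on $\Omega$. Fix $k$, and suppose that $E_k$ contains such a point. By~\eqref{eq:Estar}, it has two \emph{children}, points of $E_{k-1}$ in its box at distance at least $d$ from each other. Continuing, we obtain a binary tree. The descendants in $E$ of a node $z'\in E_i$ lie in $\Lambda^i(z'+[-2w,2w]^2)$. Since $d>4w$, these rectangles are disjoint for two siblings. So the tree has $2^k$ distinct leaves in $E$, and these require at least $2^k/21$ distinct faults.

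For $i\leq k$, let $B_i$ be the set of $(x,h)$ such that $|h-nN|\leq10N$ for some $(x,n)$ in one of the $2^{k-i}$ rectangles of level $i$. All our faults are located in $B_i$, and
\[
|B_i|\leq2^{k-i}NC^{i+1}.
\]
The set $B_i$ lies within distance $(N2^k)^C$ of $(x_0,g_{x_0}(t))$. As $|g_x-g_{x_0}|\leq N|x-x_0|$, the event $\Omega$ forces these faults to occur in a deterministic window $[t_-,t_+]\ni t$ of length $(N2^k)^C$. During this window $g_{x_0}$ changes by at most $H=(N2^k)^C$. Measure heights from $g_{x_0}(t_-)$. There are at most $(N2^k)^C$ positions for the root, and at most $C$ positions for each child relative to its parent. Hence $B_i$ belongs to a deterministic family of at most
\begin{equation}
\label{eq:entropy}
(N2^k)^C\exp(C2^{k-i})
\end{equation}
sets. Let $j_k$ be the least $j\geq0$ with $L_j^{20}>2^k$. We treat the orders below and above $j_k$ separately.

\emph{Low orders.} For $j<j_k$, cut the tree at level $i:=\lceil10\log_2L_j\rceil\leq k$, and take $y:=2^k/L_j^9\geq2^{k/2}$. Then $|B_i|\leq2^kL_j^C$, so $p_j|B_i|\leq y$ for $N$ large, uniformly in $j$. Since $N\leq2^k$, the logarithm of $H$ times the bound~\eqref{eq:entropy} is at most $Ck+Cy/L_j$, which is at most $y/4$ for $N$ large. By Lemma~\ref{lem:count} and a union bound, outside an event of probability at most $\exp(-2^{k/2}/2)$, every set $B$ in the family satisfies
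\[
D_j(B)\leq2L_j^8y=2^{k+1}/L_j .
\]
Summing over $j<j_k$, at most $2^{k+2}/N<2^k/21$ of our faults have low order. So at least one has order $j_k$ or more.

\emph{High orders.} A fault of order at least $j_k$ occurs at a point that is not $j_k$-typical, unless $j_k=0$ and the point is regular. We have $L_{j_k}\geq\max(N,2^{k/20})$. By stationarity of $\xi$, the expected number of faults of the first kind, in the relevant columns and window, is at most
\begin{equation}
\label{eq:high}
(N2^k)^C\exp\bigl(-c\max(N,2^{k/20})^{1/2}\bigr).
\end{equation}

Now sum over $k$. The low orders contribute at most $\sum_{k:2^k\geq N^{20}}k\exp(-2^{k/2}/2)$. This sum, and the sum of~\eqref{eq:high} over all $k\geq0$, tend to $0$ as $N\to\infty$. Fix $N$ so that these two sums and the probability of $\Omega^{\mathrm c}$ total less than $\eps/8$. It remains to exclude faults at regular points when $j_k=0$. This concerns only $k<20\log_2N$, and so a number of columns and a length of time that are bounded in terms of $N$. By~\eqref{eq:unsettled}, the probability of such a fault is less than $\eps/8$ once $a$ is small and $K$ is large.
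\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:crystal}]
For $r\in\Z/Q\Z$, let $A_r$ be the family of sets $W(n,s)$ for which $s$ has sign $+$ and a non-zero new symbol of address $r$. These families are disjoint, by Lemma~\ref{lem:code}(ii). Start the process as in Section~\ref{sec:rates}.

Combine Proposition~\ref{prop:sparse}, Lemma~\ref{lem:clock} and Proposition~\ref{prop:automaton}. For every $x$ and $t$, with probability at least $1-\eps/4$, column $x$ at time $t$ either is unsettled or belongs to $A_{x\bmod Q}$. By~\eqref{eq:unsettled}, the long-run expected fraction of time for which it is unsettled is at most $p_0+CN^22^N/K$, and we may assume that this is less than $\eps/4$.

Let $\mu$ be a weak limit point of the Ces\`aro averages in time of the law of the process. The process is Feller on a compact space, so $\mu\in\cI$. Under $\mu$ the counts have law $\nu_\rho$, by Example~\ref{ex:constant}, and
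\begin{equation}
\label{eq:final}
\mu\bigl(\eta_x\in A_{x\bmod Q}\bigr)\geq1-\eps/2,\text{ for all }x\in\Z .\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $N$ large, $|\xi_x-\rho N|\leq\eps N/4$ with $\nu_\rho$-probability at least $1-\eps/2$. So~\eqref{eq:final} and Lemma~\ref{lem:code}(iv) give $\mu(\eta_x\in A^+_\rho)\geq1-\eps$ for all $x$. A weak limit point of the spatial averages of $\mu$ lies in $\cI\cap\cS$, satisfies the same inequality, and gives $\xi$ the law $\nu_\rho$.

The measure $\nu_\rho$ is ergodic under translations. Hence the members of $\cI\cap\cS$ that give $\xi$ this law form a compact face of $\cI\cap\cS$. The probability of $\{\eta_0\in A^+_\rho\}$ is continuous and affine, so it attains its maximum over this face at an extreme point $\mu^+_\rho$ of $\cI\cap\cS$. By (A$_1$), its mirror image $\mu_\rho^-$ is also an extreme point. The two are distinct, since $A^+_\rho$ and $A^-_\rho$ are disjoint and $\eps<1/2$.
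\end{proof}

\end{document}
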